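\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\varsq}{\operatorname{var}^{\square}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Decay of correlations under a universal forcing]{Decay of correlations for maps with non-contracting fibers under a universal forcing}
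\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider skew products over piecewise expanding interval maps, with fibers of any dimension and with no assumption of contraction, domination or invertibility. We prove that adding a suitable function of the base point to the fiber maps produces finitely many physical measures, each exponentially mixing up to a period.

The function can be chosen once and for all. Almost every sum of a random $C^r$ series works simultaneously for \emph{every} piecewise $C^\infty$ skew product and \emph{every} coupling strength. Almost every sum of a random $C^\infty$ series works for every piecewise analytic one. For fiber maps of bounded variation along the base, and only continuous along the fiber, we deduce that exponential mixing fails only in infinite codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

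A chaotic map is usually described by its physical measures, which govern time averages on sets of positive volume, and by the speed at which correlations decay. For a skew product $F(x,y)=(T(x),G(x,y))$ over an expanding map, this description is available when the fibers are contracted.

Araujo, Galatolo and Pacifico \cite[Theorem A]{AGP} proved exponential decay of correlations for Lipschitz observables on the unit square under the following assumptions. The map $T$ is piecewise expanding, $1/T'$ has bounded $p$-variation, and $T$ has a unique absolutely continuous invariant probability, which is weakly mixing. The map $G$ is $\lambda$-Lipschitz in $y$ with $\lambda<1$. Finally $\varsq(G)<\infty$, that is, $x\mapsto G(x,\cdot)$ has bounded variation in the uniform norm.

In this paper we remove the assumptions of contraction and of mixing. Something has to be given in exchange, since $G(x,y)=y$ has no physical measure. We show that it is enough to add to $G$ an arbitrarily weak deterministic forcing $\eps\omega(x)$. The main point is the order of the quantifiers: \emph{one function $\omega$ works for all smooth $T$, all smooth $G$ and all $\eps>0$ at once.} No parameter is excluded, not even a bifurcation parameter.

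The contracting case was developed further in \cite{BM,GL}. It was extended to shrinking fibers by Kloeckner \cite{Kl} and to fibers contracted on average by Alves and Bahsoun \cite{AB}. Without contraction, exponential mixing is known for compact group extensions under non-degeneracy conditions \cite{Do,BE}, and for some partially hyperbolic or volume expanding maps under transversality conditions \cite{CL,Ts2}.

Two works are closest to ours. Tsujii \cite{Ts} proved that generic partially hyperbolic surface endomorphisms have finitely many physical measures, in line with the conjecture of Palis \cite{Pa}. He also showed that the exceptions form a shy set in the sense of \cite{HSY}, so that almost every member of a typical family is good. His theorem gives no rate of mixing, and it needs domination and a one-dimensional center. Giulietti, Marmi and Tanzi \cite{GMT} allow Lipschitz fiber maps in any dimension. They assume that the associated random system is uniformly ergodic, and obtain exponential decay up to an error which is small when the base is strongly expanding.

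As in \cite{GMT}, we compare chaotic forcing with true noise, for which finiteness of physical measures is known \cite{Ar}. As in \cite{Ts}, we perturb by a random series. The new estimate says that two amounts of noise have nearly the same effect, outside a set of forcings of \emph{doubly} exponentially small probability. This allows a union bound over a net of all smooth systems. We then remove the noise by an induction on scales. The induction borrows the interplay of strong and weak norms from Keller and Liverani \cite{KL}, and the idea of propagating resolvent bounds from multiscale analysis \cite{FS}.

\subsection{Statement of the results}

Let $I=[0,1]$, $Y=[0,1]^d$ with $d\ge1$, and $Q=I\times Y$. We write $\|f\|_{lip}$ for the sum of the supremum of $|f|$ and the Lipschitz constant of $f$. The \emph{basin} of a measure $\mu$ is the set of $z$ such that $\frac1n\sum_{t<n}\delta_{F^tz}\to\mu$ weakly. The measure is \emph{physical} if its basin has positive volume.

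\begin{definition}\label{def:EM}
A map $F:Q\to Q$ has \emph{property} (EM) if there are probability measures $\eta_1,\dots,\eta_R$, permuted by $F_*$, such that:
\begin{enumerate}
\item Lebesgue almost every point of $Q$ lies in the basin of the average of the measures in one of the cycles of this permutation;
\item for each $l\ge1$ there are $C_l>0$ and $\Lambda_l<1$ such that, for all $a$, all Lipschitz $f_0,\dots,f_l$ and all $0\le t_0\le\dots\le t_l$,
\[
\Big|\int\prod_{i=0}^l f_i\circ F^{t_i}\,d\eta_a-\prod_{i=0}^l\int f_i\circ F^{t_i}\,d\eta_a\Big|
\le C_l\,\Lambda_l^{\min_i(t_i-t_{i-1})}\prod_{i=0}^l\|f_i\|_{lip}.
\]
\end{enumerate}
\end{definition}

Such a map has finitely many physical measures. They are ergodic, and exponentially mixing of all orders up to a period. For $R=1$ and $l=1$ this is the conclusion of \cite[Theorem A]{AGP}.

\smallskip\noindent\emph{The forcing.}
Fix a $C^\infty$ function $\chi:\RR\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Let $U_{j,i}$ be independent and uniform on $[-1,1]^d$, and put
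\begin{equation}\label{eq:omega}
\omega(x)=\sum_{j\ge0}a_j\sum_{i=0}^{2^j}U_{j,i}\,\chi(2^jx-i).
\end{equation}
We use two choices of amplitudes.
\begin{itemize}
\item \emph{Type I}: $a_j=2^{-\alpha j}$ for a fixed $\alpha>1$. Then $\omega\in C^r$ for all $r<\alpha$.
\item \emph{Type II}: $a_j=2^{-j^2}$. Then $\omega\in C^\infty$.
\end{itemize}
Let $\pi:\RR^d\to Y$ be the nearest point projection. For $T:I\to I$, $G:Q\to\RR^d$ and $\eps>0$ we set
\[
F_{\eps\omega}(x,y)=\big(T(x),\ \pi(G(x,y)+\eps\omega(x))\big).
\]
The projection only keeps orbits inside $Q$. It has no effect on a trapping region.

\smallskip\noindent\emph{The maps.}
For $\varphi$ from $I$ to a Banach space and $0<s\le1$, put
\[
\Osc(\varphi,\delta)=\int_I\esssup_{x'\in I,\,|x'-x|<\delta}\|\varphi(x')-\varphi(x)\|\,dx,
\qquad|\varphi|_s=\sup_{\delta>0}\delta^{-s}\Osc(\varphi,\delta).
\]
If $T$ is piecewise monotonic, let $\tau_i$ be its inverse branches, extended to $I$ as continuous functions which are locally constant outside their domains. Put $g_i=|\tau_i'|$. The transfer operator of $T$ is $\cP\varphi=\sum_ig_i\cdot\varphi\circ\tau_i$.

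For integers $1/s\ge1$ and $K\ge2$, let $\mathcal S(s,K)$ be the set of pairs $(T,G)$ such that:
\begin{itemize}
\item[(H1)] $T$ has at most $K$ branches, is $C^1$ with $|T'|\ge1+1/K$ on the interior of each, and $|g_i|_s\le K$;
\item[(H2)] $\|\cP^n\varphi\|_\infty\le K(1-1/K)^n|\varphi|_s+K\|\varphi\|_1$ for all $n\ge0$;
\item[(H3)] $G$ is Borel, continuous in $y$, bounded by $K$, and for all $\delta>0$
\[
\int_I\sup\big\{|G(x',y)-G(x'',y)|:\ x',x''\in I\cap(x-\delta,x+\delta),\ y\in Y\big\}\,dx\le K\delta^s .
\]
\end{itemize}
These conditions only keep track of constants. Suppose that $T$ has finitely many $C^1$ branches, $\inf|T'|>1$, and $1/|T'|$ has bounded $p$-variation. Then (H1) and (H2) hold for any $s\le1/p$ and some $K$, by Keller's theorem \cite[Lemma 2.7, Theorems 3.2, 3.3 and 3.5]{Ke}; see also \cite[Section 3]{AGP}. The integral in (H3) is at most $2\delta\varsq(G)$.

The distance between two pairs with the same number of branches is
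\[
\sum_i\big(\|\tau_i-\hat\tau_i\|_\infty+\|\tau_i'-\hat\tau_i'\|_1\big)+\int_I\sup_y|G(x,y)-\hat G(x,y)|\,dx .
\]
Otherwise it is infinite. Let $\mathcal N(\cG,\delta)$ be the least number of $\delta$-balls centered in a family $\cG$ which cover $\cG$.

\begin{maintheorem}\label{thm:A}
Let $\cG\subset\mathcal S(s,K)$, and assume one of the following.
\begin{itemize}
\item[(I)] The forcing is of type I and $\log\mathcal N(\cG,\delta)=O(\delta^{-c_*})$, where $c_*>0$ is a constant depending only on $s,K,d,\alpha$.
\item[(II)] The forcing is of type II, every $G$ in the family is $K$-Lipschitz in $y$, and $\log\mathcal N(\cG,\delta)$ is bounded by a polynomial in $|\log\delta|$.
\end{itemize}
Then almost every $\omega$ has the following property. For \textbf{every} $(T,G)\in\cG$ and \textbf{every} $\eps>0$, the map $F_{\eps\omega}$ has property {\rm(EM)}.

Moreover, the number $R$ is bounded uniformly over $\cG$ and over $\eps$ in compact subsets of $(0,\infty)$.
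\end{maintheorem}

We call $(T,G)$ \emph{piecewise $C^\infty$} (or \emph{piecewise analytic}) if $I$ has a finite partition into intervals $I_i$ such that $T$ and $G$ extend from the interiors of $I_i$ and $I_i\times Y$ to $C^\infty$ (or analytic) maps near their closures, with $|T'|>1$ there.

\begin{corollary}[universal forcing]\label{cor:univ}
For almost every $\omega$ of type I, the map $F_{\eps\omega}$ has property {\rm(EM)} for every piecewise $C^\infty$ pair $(T,G)$ and every $\eps>0$. For almost every $\omega$ of type II, the same holds for every piecewise analytic pair.
\end{corollary}

For instance, a single $C^\infty$ forcing works for all quadratic maps and all H\'enon maps on their trapping regions, at all parameters and over all piecewise analytic expanding bases.

The next result concerns the class of \cite[Theorem A]{AGP}, with contraction replaced by continuity and with no mixing hypothesis.

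\begin{corollary}[infinite codimension]\label{cor:fam}
Let $T$ have finitely many $C^1$ branches, with $\inf|T'|>1$ and $1/|T'|$ of bounded $p$-variation. Let $G_t:Q\to Y$, $t\in[0,1]^n$, be continuous in $y$ and H\"older in $t$ for the uniform norm, with $\sup_t\varsq(G_t)<\infty$.

Then for almost every $\omega$ of type I, the map $F_{\eps\omega}$ defined by $(T,G_t)$ has property {\rm(EM)} for every $t$ and every $\eps>0$. If the $G_t$ are uniformly Lipschitz in $y$, this also holds for type II.
\end{corollary}

\begin{remark}
Property (EM) implies a logarithm law. Let $F^q$ preserve $\eta=\eta_a$, and suppose that the local dimension $d_\eta(z_0)$ exists. By \cite{Ga}, for $\eta$-almost every $z$ the hitting time of $B_r(z_0)$ under $F^q$ is $r^{-d_\eta(z_0)+o(1)}$.
\end{remark}

\begin{remark}
In Corollary~\ref{cor:univ} the maps must be more regular than the forcing; see Section~\ref{sec:ex}. We do not determine the smallest possible gap in regularity. We also do not treat analytic forcings, nor exhibit an explicit $\omega$. When the fibers are contracted, the proof works with $\omega=0$ and gives back \cite[Theorem A]{AGP}; see Section~\ref{sec:contr}.
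\end{remark}

\subsection{Organization of the text}

In Section~\ref{sec:op} we introduce transfer operators with noise. Section~\ref{sec:prob} contains the only probabilistic step, an estimate which holds simultaneously for all systems in $\cG$. In Section~\ref{sec:ms} we deduce that the operators are asymptotically periodic, uniformly as the noise vanishes. Theorem~\ref{thm:A} is proved in Section~\ref{sec:phys}. The corollaries and some examples are in Section~\ref{sec:cor}, and Section~\ref{sec:not} lists the norms.

\section{Transfer operators with noise}\label{sec:op}

It is enough to treat $\eps\in[1/K_1,K_1]$ for a fixed integer $K_1$. A \emph{system} is a triple $(T,G,\eps)$, and we add $|\eps-\hat\eps|$ to the distance. The letter $C$ denotes constants which, until Section~\ref{sec:per}, depend only on $s,K,d,\alpha,\chi,K_1$. The exponents $\theta,c_0,c_1,\kappa$ and the integers $M,r,B$ chosen below do not depend on $K_1$.

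Extend $G$ to $I\times\RR^d$ by $G(x,y)=G(x,\pi y)$, and put
\[
F(x,y)=(T(x),G(x,y)+\eps\omega(x)).
\]
Fix a cube $Z\supset Y$ with integer vertices which contains all points $G(x,y)+\eps\omega(x)+v$ with $v\in[-1,1]^d$, for all systems and all $\omega$. Let $\Omega=I\times Z$.

The Lipschitz map $\mathrm{id}\times\pi$ is the identity on $Q$ and semiconjugates $F$ to $F_{\eps\omega}$. So it suffices to prove (EM) for $F$ on $\Omega$.

\subsection{Lasota--Yorke inequalities}

We extend complex functions $u\in L^1(\Omega)$ by zero, and also view them as maps $I\to L^1(Z)$. Put
\begin{gather*}
\|u\|_{\infty,1}=\esssup_x\|u(x)\|_{L^1(Z)},\qquad
[u]=|u|_s+\sup_{v\ne0}|v|^{-s}\|u(\cdot,\cdot+v)-u\|_1,\\
\|u\|_{(k)}=\|u\|_{\infty,1}+2^{-k}[u],\qquad k\ge0 .
\end{gather*}
The norms $\|\cdot\|_{(k)}$ are equivalent and define one Banach space $\mathcal B$. Operator norms are denoted by the same symbols. Multiplication by $f$ has norm at most $C\|f\|_{lip}$ for each $\|\cdot\|_{(k)}$.

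Let $\rho_k$ be the uniform probability density on $[-2^{-k},2^{-k}]^d$, and define
\[
(\mathcal K_ku)(x)=\rho_k*\big(G(x,\cdot)+\eps\omega(x)\big)_*u(x),\qquad\cL_k=\cP\mathcal K_k .
\]
Thus $\cL_k$ is the transfer operator of $F$ followed by a noise of size $2^{-k}$ in the fiber. A \emph{word of level $k$ and length $n$} is a product of $n$ operators $u\mapsto\cL_j(fu)$ with $0\le j\le k$ and $\|f\|_{lip}\le1$. It is \emph{plain} if every $f$ equals $1$.

\begin{lemma}\label{lem:LY}
There is $\theta<1$ such that every word $W$ of level $k$ and length $n\ge1$ satisfies
\[
\|Wu\|_1\le\|u\|_1,\qquad\|Wu\|_{(k)}\le C\|u\|_{(k)},\qquad\|Wu\|_{(k)}\le C\theta^n\|u\|_{(0)}+C\|u\|_1 .
\]
\end{lemma}

\begin{proof}
Write $\bar u(x)=\|u(x)\|_{L^1(Z)}$. Then $\overline{Wu}\le\cP^n\bar u$ and $|\bar u|_s\le[u]$. This gives the first inequality and, by (H2),
\begin{equation}\label{eq:sup}
\|Wu\|_{\infty,1}\le K\|u\|_{\infty,1},\qquad\|Wu\|_{\infty,1}\le K(1-1/K)^n[u]+K\|u\|_1 .
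\end{equation}

Consider one factor and put $U=\mathcal K_j(fu)$. We have $\|\rho_j(\cdot+v)-\rho_j\|_1\le C2^j|v|$, and $f$ and $\omega$ are uniformly Lipschitz. So (H3) gives
\begin{equation}\label{eq:oscU}
\Osc(U,\delta)\le\Osc(u,\delta)+C2^j\delta^s\|u\|_{\infty,1}.
\end{equation}
For $g,g'\ge0$ and two values $U_1,U_2$ of $U$,
\begin{equation}\label{eq:elem}
\|gU_1-g'U_2\|\le|g-g'|\,\|U\|_{\infty,1}+\min(g,g')\,\|U_1-U_2\| .
\end{equation}
Apply this to each term of $\cP U(x)-\cP U(x')$, integrate in $x$ and change variables by $\tau_i$. With $\lambda=1+1/K$, (H1) gives
\[
\Osc(\cP U,\delta)\le\Osc(U,\delta/\lambda)+C\delta^s\|U\|_{\infty,1}.
\]
Translations in $y$ are controlled by the convolution with $\rho_j$. Hence $[\cL_j(fu)]\le\lambda^{-s}[u]+C2^j\|u\|_{\infty,1}$. Iterating and using \eqref{eq:sup},
\[
[Wu]\le\lambda^{-sn}[u]+C2^k\|u\|_{\infty,1}.
\]
The second inequality follows.

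For the third, write $W=W''W'$ with $W''$ of length $\lceil n/2\rceil$. Then
\[
\|Wu\|_{(k)}\le C\|W'u\|_{\infty,1}+\lambda^{-sn/2}\|W'u\|_{(k)},
\]
and we apply the second bound in \eqref{eq:sup} to $W'$.
\end{proof}

Fix an integer $M\ge1$ with $\theta^M\le1/8$. A word $W$ of level $j$ and length at least $Mk$ then satisfies
\begin{equation}\label{eq:reg}
\|Wu\|_{(j)}\le C2^{-3k}\|u\|_{(0)}+C\|u\|_1\le C2^{-k}\|u\|_{(2k)}+C\|u\|_1 .
\end{equation}

\begin{lemma}\label{lem:dep}
Let $W$ and $\hat W$ be the same word, of level $k$ and length $n$, for two systems at distance at most $\delta\le1$ and the same $\omega$. Then $\|(W-\hat W)u\|_1\le Cn2^k\delta^s\|u\|_{(k)}$.
\end{lemma}

\begin{proof}
By telescoping and Lemma~\ref{lem:LY} we may take $n=1$. We have $\|(\mathcal K_j-\hat{\mathcal K}_j)(fu)\|_1\le C2^j\delta\|u\|_{\infty,1}$. For $U=\mathcal K_j(fu)$, inequality \eqref{eq:elem} at Lebesgue points of $U$ gives
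\[
\|(\cP-\hat\cP)U\|_1\le\delta\|U\|_{\infty,1}+\Osc(U,2\delta).
\]
Now use \eqref{eq:oscU}.
\end{proof}

\subsection{Finite rank approximation}

For $\delta=2^{-i}\le1$, let $\{\phi_a\}$ be the multilinear hat functions of the grid of mesh $\delta$ in $\Omega$. They form a partition of unity. We call $\phi_a/\|\phi_a\|_{lip}$ a \emph{normalized hat}. Put
\[
\Pi_\delta u=\sum_a\frac{\int\phi_au}{\int\phi_a}\,\phi_a .
\]
This operator has a symmetric stochastic kernel, bounded by $C\delta^{-d-1}$ and supported within distance $C\delta$ of the diagonal. There are at most $C\delta^{-d-1}$ hats, each of Lipschitz norm at most $C/\delta$. Therefore
\begin{equation}\label{eq:Pi}
\|\Pi_\delta u\|_1\le\|u\|_1,\qquad\|u-\Pi_\delta u\|_1\le C\delta^s[u],\qquad\|\Pi_\delta u\|_{(0)}\le C\delta^{-d-2}\|u\|_1 .
\end{equation}
Also, for any operator $W$ and any $\delta',\delta''\ge\delta$,
\begin{equation}\label{eq:entries}
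\|\Pi_{\delta'}W\Pi_{\delta''}\|_1\le C\delta^{-2d-4}\max\Big|\int f'\,Wf''\Big|,
\end{equation}
where $f'$ and $f''$ run over the normalized hats of meshes $\delta'$ and $\delta''$.

\section{An almost sure estimate, uniform in the system}\label{sec:prob}

\subsection{Crowded orbits}

Fix integers $b,n$ and a finite set $E\subset I$, and let $\delta=2^{-b}$. A time $t\in[0,n)$ is \emph{crowded} for $x$ if $T^tx$ is at distance less than $\delta$ from $E$, or from $T^{t'}x$ for some other $t'\in[0,n)$. Let $N(x,E)$ be the number of \emph{blocks} $[ib,(i+1)b)$ which contain a crowded time.

\begin{lemma}\label{lem:crowd}
There is $c_1>0$, depending only on $K$, such that for all large $b$ and all $n,\#E\le2^{c_1b}$,
\[
\Leb\{x:N(x,E)\ge r\}\le2^{-c_1br}\quad(r\ge1),\qquad\text{and hence}\qquad\int_I2^{c_1bN(x,E)/2}\,dx\le2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Call \emph{basic} the intervals of length at most $3\delta$ and the sets $S_j=\{x:|T^jx-x|<\delta\}$, $j\ge1$. We claim that there is $c>0$ such that $\|\cP^b1_S\|_\infty\le2^{-cb}$ for all basic $S$ and large $b$.

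Put $\theta_0=1-1/K\ge\frac12$. For an interval $J$, (H2) gives
\begin{equation}\label{eq:J}
\cP^j1_J\le4K\theta_0^j+K|J| .
\end{equation}
Using rational endpoints, this holds for all $J$ outside a single null set. It proves the claim for intervals.

Choose $\beta\in(0,1)$ with $K^\beta\theta_0<1$, and let $b'=\lfloor\beta b\rfloor$. On each branch of $T^j$, the function $T^jx-x$ is monotone, with derivative of modulus at least $1/K$. So for $j\le b'$ the set $S_j$ consists of at most $K^{\beta b}$ intervals of length at most $2K\delta$, and \eqref{eq:J} applies.

For $j>b'$ we have $\cP^{b'}1_{S_j}(z)=\cP^{b'}1_J(z)$, where $J$ is the $\delta$-neighborhood of $T^{j-b'}z$. We apply \eqref{eq:J}, and then $\|\cP^{b-b'}1\|_\infty\le K$. The claim follows.

\emph{Step 2.} Let $c_1\le c/8$, and let $S$ be a union of at most $2^{c_1b+1}$ basic sets. Then $\|\cP^t1_S\|_\infty\le2K2^{(c_1-c)b}$ for $t\ge b$. If $t_1<\dots<t_j$ are at least $b$ apart, it follows that
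\[
\Leb\bigcap_iT^{-t_i}S=\int\cP^b1_S\,\cP^{t_j-t_{j-1}}1_S\cdots\cP^{t_2-t_1}1_S\,\cP^{t_1}1\le K\big(2K2^{(c_1-c)b}\big)^j .
\]
An orbit which visits $S$ in at least $r$ blocks before time $n$ has $j=\lceil r/2\rceil$ such visits, and there are at most $n^j$ choices of times. So for every real $r>0$ these orbits have measure at most $2^{-cbr/4}$.

\emph{Step 3.} Let $S$ be the union of the sets $S_j$ with $j<n$ and the $\delta$-neighborhood of $E$. If $t$ is crowded, then $T^tx$ is within $\delta$ of a point $T^{t'}x\in S$ with $t'\le t$.

Let $\beta'>0$. By Step 2, the orbits which visit $S$ in at least $\beta'r$ blocks have measure at most $2^{-cb\beta'r/4}$.

For each of the other orbits, record the blocks in which it visits $S$. For each such block, record also its itinerary through the dyadic intervals of length $\delta$. A block has at most $K^b(1+b2^b)$ itineraries, because each iterate is monotone on each branch of $T^b$. So there are at most $2^{C_1b\beta'r}$ records, where $C_1$ depends only on $K$.

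A record determines at most $n$ intervals of length $3\delta$ which contain $T^tx$ for all crowded $t$. Applying Step 2 to their union,
\[
\Leb\{N\ge r\}\le2^{-cb\beta'r/4}+2^{C_1b\beta'r-cbr/4}.
\]
Take $\beta'=c/(8C_1)$ and then $c_1$ small.
\end{proof}

\subsection{High moments}

A \emph{$(k,r)$-integral} is an expression
\begin{equation}\label{eq:Xi}
\Xi=\int_\Omega f_n\,\mathcal M_{n-1}f_{n-1}\cdots\mathcal M_1f_1\,\mathcal M_0f_0,\qquad n\le k^3,
\end{equation}
with real functions $f_t$ such that $\|f_t\|_{lip}\le1$. Each $\mathcal M_t$ is some $\cL_j$, except at $r\ge1$ \emph{marked} times. At a marked time, $\mathcal M_t=\cL_j-\cL_{j'}$ with $j,j'\ge k$. The marked times are required to be more than $k$ apart.

Put $b=\lfloor k/(4\alpha)\rfloor$ in case (I) and $b=\lfloor\sqrt k/4\rfloor$ in case (II). In both cases $a_{b+1}\ge2^{-k/4}/C$.

\begin{lemma}\label{lem:mom}
There is $c_0\in(0,\frac16]$, depending only on $K$ and $\alpha$, such that for all large $k$, every system and every $(k,r)$-integral,
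\[
\mathbb P\big(|\Xi|>2^{-2c_0kr}\big)\le\exp\big(-2^{c_1b/2}\big).
\]
\end{lemma}

\begin{proof}
Appending $k$ factors $\cL_0$ with $f_t=1$ does not change $\Xi$. So we may assume that $n\le2k^3$ and that each marked time is followed by at least $k$ factors. Let $\xi_t$ be $\rho_j$ or $\rho_j-\rho_{j'}$, according to $\mathcal M_t$. Then $\Xi=\int_I\Psi(x)\,dx$, where
\[
\Psi(x)=\int_Zdy_0\int\prod_{t=0}^nf_t(T^tx,y_t)\prod_{t<n}\xi_t(v_t)\,dv_t,\qquad
y_{t+1}=G(T^tx,y_t)+\eps\omega(T^tx)+v_t .
\]
Note that $\Psi(x)$ depends on $\omega$ only through the values $\omega(T^tx)$, $t<n$.

Choose an even integer $p$ with $2^{c_1b/2}\le p\le2^{c_1b}/n$. We estimate
\[
\EE\,\Xi^p=\int_{I^p}\EE\prod_{i=1}^p\Psi(x_i)\,dx_1\cdots dx_p .
\]
Fix $x_1,\dots,x_p$. For $x_i$ we define crowded times by taking for $E$ the union of the other $p-1$ orbit segments of length $n$. Let $N_i$ be the corresponding number of blocks.

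Put $\sigma=1$ in case (I) and $\sigma=\lfloor k/(4\log_2K)\rfloor$ in case (II). A marked time $t$ is \emph{free} for $x_i$ if $[t,t+\sigma)$ contains a time $t^*$ which is not crowded. Let $r_i$ be the number of marked times which are not free for $x_i$. In case (I) they lie in different blocks, so $r_i\le N_i$. In case (II) we have $r_i\sigma\le bN_i$. In both cases
\begin{equation}\label{eq:ri}
kr_i\le C_0bN_i,\qquad\text{with }C_0=C_0(K,\alpha).
\end{equation}

For each free $t$ choose one $t^*$, and a coefficient $U_{b+1,i'}$ in \eqref{eq:omega} whose bump equals $1$ at $T^{t^*}x_i$. This bump vanishes at all the other points of the $p$ orbit segments. So the chosen coefficients are distinct, and each of them enters $\prod_i\Psi(x_i)$ only once, additively.

We integrate first over these coefficients. The effect is to convolve each $\xi_{t^*}$ with the uniform density on a cube of side $2\eps a_{b+1}$.

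After this, the steps from $t$ to $t^*$ act on measures on $Z$ with total variation norm at most $C2^{-k/2}$. To see it, start at a point $y_t$. Compare two values of $v_t$, which differ by at most $C2^{-k}$, keeping the later $v$'s fixed. Up to time $t^*+1$ the two trajectories stay within $C2^{-3k/4}$ of each other. In case (I) this is because $t^*=t$, and in case (II) it is because $K^\sigma\le2^{k/4}$. So the products of the factors $f_{t'}$, $t<t'\le t^*$, differ by at most $C2^{-3k/4}$. The two final uniform densities differ in $L^1$ by at most $C2^{-3k/4}/a_{b+1}\le C2^{-k/2}$.

The intervals $[t,t^*]$ are disjoint. The remaining steps have norm at most $1$, or $2$ if marked. Take $c_0=\min(\frac16,\frac{c_1}{12C_0})$. By \eqref{eq:ri},
\[
\Big|\EE\prod_i\Psi(x_i)\Big|\le\prod_iC^r2^{-3c_0k(r-r_i)}\le\big(C^r2^{-3c_0kr}\big)^p\prod_i2^{c_1bN_i/4}.
\]

Now $N_i\le N_i^-+N_i^+$, where $N_i^-$ uses only the orbits of $x_1,\dots,x_{i-1}$ as the set $E$, and $N_i^+$ only those of $x_{i+1},\dots,x_p$. Integrating over $x_p,x_{p-1},\dots,x_1$ in turn, Lemma~\ref{lem:crowd} gives $\int\prod_i2^{c_1bN_i^-/2}\le2^p$. The opposite order gives the same bound for $N_i^+$. By the Cauchy--Schwarz inequality,
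\[
\EE\,\Xi^p\le\big(2C^r2^{-3c_0kr}\big)^p .
\]
Markov's inequality bounds the probability in the statement by $e^{-p}$.
\end{proof}

\subsection{All systems at once}

\begin{proposition}\label{pr:unif}
Given integers $r_0$ and $B$, there is $c_*>0$ with the following property. Under the hypotheses of Theorem~\ref{thm:A}, for almost every $\omega$ there is $k_\omega$ such that
\[
|\Xi|\le2^{-c_0kr}
\]
for all $k\ge k_\omega$, all $r\le r_0$, all systems with $(T,G)\in\cG$, and all $(k,r)$-integrals of the following kind: the indices $j,j'$ are at most $Bk$, and each $f_t$ is $1$ or a normalized hat of mesh at least $2^{-Bk}$.
\end{proposition}

\begin{proof}
The logarithm of the number of such expressions is $O(k^4)$. Take a minimal $\delta$-net of systems, with $\delta^s=2^{-(B+r_0+1)k}$. The logarithm of its cardinality is $O(2^{c_*(B+r_0+1)k/s})$ in case (I), and polynomial in $k$ in case (II). With
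\[
c_*=\frac{c_1s}{16\alpha(B+r_0+1)},
\]
all these logarithms are $o(2^{c_1b/2})$.

By Lemma~\ref{lem:mom} and the Borel--Cantelli lemma, almost surely $|\Xi|\le2^{-2c_0kr}$ at all points of the net, for all large $k$. By Lemma~\ref{lem:dep}, replacing a system by a nearest point of the net changes $\Xi$ by at most $C2^{r_0}k^32^{-(r_0+1)k}$.
\end{proof}

\section{Removing the noise}\label{sec:ms}

Choose $\kappa>0$, an even integer $r$, and an integer $B$ such that
\[
\frac{2(2d+4)\kappa}{s}\le\frac{c_0}2,\qquad\frac{c_0\kappa r}4\ge\frac{3(2d+4)}s+2,\qquad B\ge\frac6{s\kappa}.
\]
Apply Proposition~\ref{pr:unif} with $r_0=r$ and this $B$. This defines $c_*$. From now on $\omega$ is a fixed forcing given by that proposition, and the argument is deterministic.

\subsection{Three operator estimates}

For $k\ge1$ put $h=\lfloor\kappa k\rfloor$ and
\[
X_k=\cL_h^{Mk},\qquad\Gamma_k=\Pi_{2^{-2h/s}},\qquad A_k=X_k\Gamma_k^2X_k,\qquad\Delta_k=\cL_{2k}-\cL_k .
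\]
The operator $A_k$ has finite rank.

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item[(a)] $\|X_k\Gamma_ku\|_{(j)}\le C\|u\|_1$ for all $k\ge1$ and $j\ge h$.
\end{enumerate}
Moreover, there is $c>0$ such that the following hold for all large $k$, uniformly in the system.
\begin{enumerate}
\item[(b)] If each of $V_1,\dots,V_r$ is a product of $2Mk$ factors from $\{\cL_k,\cL_{2k}\}$, then
\[
\|(V_1-A_k)\cdots(V_r-A_k)\|_{(2k)}\le2^{-ck}.
\]
\item[(c)] If $k',k''\le k$, and $W,W'$ are plain words of level $2k$ and length at most $k^2$, then
\[
\|\Gamma_{k'}W'\Delta_kW\Gamma_{k''}\|_1\le2^{-ck}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Pi} and the choice of $\kappa$ we have $\|\Gamma_ku\|_{(0)}\le C2^k\|u\|_1$. So (a) follows from \eqref{eq:reg}.

In (c), the entries in \eqref{eq:entries} are $(k,1)$-integrals. So the norm is at most $C2^{c_0k/2}2^{-c_0k}$.

We prove (b). By \eqref{eq:reg}, $\|X_ku\|_{(h)}\le C\|u\|_{(2k)}$. By \eqref{eq:Pi}, the function $v=(1-\Gamma_k^2)X_ku$ then satisfies
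\[
\|v\|_1\le C2^{-h}\|u\|_{(2k)},\qquad\|v\|_{(0)}\le C2^k\|u\|_{(2k)}.
\]
Applying \eqref{eq:reg} to $X_kv$ gives $\|X_k^2-A_k\|_{(2k)}\le C2^{-h}$. So it is enough to bound $E_1\cdots E_r$, where $E_i=V_i-X_k^2$.

Let $E=E_2\cdots E_r$. Telescope each of $E_2,E_4,\dots,E_r$ into $2Mk$ terms with a single factor $\cL_k-\cL_h$ or $\cL_{2k}-\cL_h$. Expand the other $E_i$ as differences. An entry of $E$ becomes a signed sum of at most $Ck^r$ integrals of type $(h,r/2)$.

Take $\delta=2^{-3k/s}$. For large $k$ we have $h\ge\kappa k/2$, so $Bh\ge3k/s$ and Proposition~\ref{pr:unif} applies with $h$ in place of $k$. By \eqref{eq:entries} and the choice of $r$,
\[
\|\Pi_\delta E\Pi_\delta\|_1\le Ck^r2^{-2k}.
\]
Hence, by \eqref{eq:Pi} and Lemma~\ref{lem:LY},
\[
\|Eu\|_1\le Ck^r2^{-2k}\|u\|_1+C\delta^s\big([u]+[Eu]\big)\le C2^{-k}\|u\|_{(2k)} .
\]
Finally $E_1$ is a difference of two words of length $2Mk$. So \eqref{eq:reg} gives $\|E_1E\|_{(2k)}\le C2^{-k}$.
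\end{proof}

\subsection{Induction on scales}

Put $\gamma=c/(100r)$. Fix a large $k_0$, the same for all systems, and let $\KK=\{2^ik_0:i\ge1\}$. Define
\[
\ell=2Mk_0,\qquad A'=X_{k_0}\Gamma_{k_0},\qquad A''=\Gamma_{k_0}X_{k_0},\qquad A=A'A''=A_{k_0},\qquad D_k=\cL_k^\ell-A .
\]
For $j\ge k\ge k_0$ we have $\|D_k\|_{(j)}\le C$, where $C$ does not depend on $k_0$. We shall see that subtracting the fixed finite rank operator $A$ leaves a small spectral radius at all noise levels.

\begin{lemma}\label{lem:ind}
If $k_0$ is large, then for all $k\in\KK$ and $|w|\le2^{\gamma k_0}$ the inverse $\cR_k(w)=(1-wD_k)^{-1}$ exists on $\mathcal B$, and $\|\cR_k(w)\|_{(k)}\le2^{ck/5}$. Moreover,
\begin{equation}\label{eq:cauchy}
\sup_{|w|\le2}\big\|A''\big(\cR_{2k}(w)-\cR_k(w)\big)A'\big\|_1\le C2^{-ck/20}.
\end{equation}
\end{lemma}

\begin{proof}
For $k\in\KK$ put $m=rk/k_0$ and $\vartheta=2^{\gamma k_0m}=2^{ck/100}$. We take $k_0$ so large that the constants $C$ below are at most $2^{\gamma k_0}$, and the polynomials in $k$ below are at most $\vartheta$. Write $D=D_k$ and $\tilde D=D_{2k}$. Then $|w|^n$, $\|D^n\|_{(2k)}$ and $\|\tilde D^n\|_{(2k)}$ are at most $\vartheta^{n/m}$. The bound to be proved is $\|\cR_k\|_{(k)}\le\vartheta^{20}$.

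\emph{The first scale.} For $k=2k_0$, Lemma~\ref{lem:three}(b) at $k_0$ gives $\|(wD)^r\|_{(k)}\le\frac12$. So $\|\cR_k\|_{(k)}\le2r\vartheta$.

\emph{Comparison of two scales.} We claim that
\begin{equation}\label{eq:key}
\|\tilde D^m(\tilde D-D)D^i\tilde D^{m-i}\|_{(2k)}\le C^m\ell\,2^{-ck}\le\vartheta^{-98},\qquad0\le i\le m .
\end{equation}
Write $\tilde D-D=\sum_{a<\ell}\cL_{2k}^a\Delta_k\cL_k^{\ell-1-a}$ and expand. This gives $\ell4^m$ monomials in $\cL_k,\cL_{2k},A$, each with a single factor $\Delta_k$.

Read a monomial from $\Delta_k$ to the right. Either we meet $A$ after fewer than $m\ell=2Mkr$ factors, or the first $2Mkr$ factors form a product $V_1\cdots V_r$ as in Lemma~\ref{lem:three}(b). In the second case, this product is within $2^{-ck}$ of a signed sum of $2^r-1$ products in which some $V_i$ are replaced by $A_k$. We make this substitution, and do the same on the left of $\Delta_k$.

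Every resulting term contains a factor $A_{k'}W'\Delta_kWA_{k''}$ with $k',k''\in\{k_0,k\}$, where $W,W'$ are plain words of length at most $2Mkr$. By Lemma~\ref{lem:three}(a) and (c), this factor has norm at most $C2^{-ck}$. The other factors contribute at most $C^m$. This proves \eqref{eq:key}.

\emph{The inductive step.} Assume $\|\cR_k\|_{(k)}\le\vartheta^{20}$. Expand $D^m$, and apply \eqref{eq:reg} to $\cL_k^{m\ell}$ and Lemma~\ref{lem:three}(a) to the monomials containing $A$. This gives $\|D^mu\|_{(k)}\le C^m\|u\|_{(2k)}$. Since $\cR_k=\sum_{n<m}(wD)^n+\cR_k(wD)^m$, we get $\|\cR_k\|_{(2k)}\le\vartheta^{23}$.

Consider the approximate inverse
\[
S=\sum_{n<3m}(w\tilde D)^n+w^{3m}\tilde D^mD^m\cR_k\tilde D^m,\qquad\|S\|_{(2k)}\le\vartheta^{30}.
\]
A direct computation gives
\begin{align*}
(1-w\tilde D)S-1={}&-w^{3m}\sum_{i<m}\tilde D^{m-1-i}\big[\tilde D^m(\tilde D-D)D^i\tilde D^{m-i}\big]\tilde D^i\\
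&-w^{3m+1}\big[\tilde D^m(\tilde D-D)D^m\big]\cR_k\tilde D^m .
\end{align*}
By \eqref{eq:key}, the norm of this is at most $m\vartheta^{-94}+\vartheta^{-70}\le\frac12$. So on the whole disc $1-w\tilde D$ has a right inverse of norm at most $2\vartheta^{30}$.

The set of $w$ in the disc at which $1-w\tilde D$ is invertible contains $0$ and is open. It is also closed, because the inverse is uniformly bounded on it. Hence $\cR_{2k}$ exists on the disc, and $\|\cR_{2k}\|_{(2k)}\le\vartheta^{40}=2^{c(2k)/5}$.

\emph{Proof of \eqref{eq:cauchy}.} Expand in powers of $w$. For $n\le90m$, expanding $A''(\tilde D^n-D^n)A'$ as above gives at most $n2^n\ell$ monomials. Each contains a factor as in Lemma~\ref{lem:three}(c), and its other factors are contractions of $L^1$. These values of $n$ contribute at most $C^m\ell2^{-ck}\le\vartheta^{-5}$.

For $n>90m$ we use Cauchy's estimates, by which $\|D^n\|_{(k)}$ and $\|\tilde D^n\|_{(2k)}$ are at most $\vartheta^{40}2^{-\gamma k_0n}$. Since $\gamma k_0\ge2$, Lemma~\ref{lem:three}(a) shows that these terms contribute at most $C\vartheta^{40-45}$.
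\end{proof}

\subsection{Asymptotic periodicity}\label{sec:per}

From now on constants may depend on $\omega$ and on the system, unless we say otherwise. A quantity is \emph{exponentially small} if it is $O(2^{-c'k})$ for some $c'>0$, as $k\to\infty$ in $\KK$.

\begin{proposition}\label{pr:per}
There is $R$, independent of the system, with the following property. For each system there are $q\ge1$ and $C_2,c_2>0$ such that, for all large $k\in\KK$ and all $n\ge C_2k$:
\begin{enumerate}
\item $\|\cL_k^{n+q}-\cL_k^n\|_{(k)}\le2^{-c_2k}$;
\item $\cL_k^n$ is within $2^{-c_2k}$, in the norm $\|\cdot\|_{(k)}$, of an operator of rank at most $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a determinant.} Let $V$ be the span of the hats which define $\Gamma_{k_0}$. Put $H_k=\cL_k^\ell$, $\Sigma_k(w)=A''\cR_k(w)A'|_V$ and $d_k(w)=\det(1-w\Sigma_k(w))$. Where $d_k(w)\neq0$,
\begin{equation}\label{eq:wood}
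(1-wH_k)^{-1}=\cR_k+w\cR_kA'(1-w\Sigma_k)^{-1}A''\cR_k .
\end{equation}
If $d_k(w)=0$, take $v\ne0$ with $v=w\Sigma_kv$. Then $\cR_kA'v$ is an eigenvector of $H_k$ with eigenvalue $1/w$, and so $|w|\ge1$.

By Lemma~\ref{lem:ind}, $\Sigma_k$ and $d_k$ converge exponentially fast on $|w|\le2$, and are bounded there independently of the system. The limit $d_\infty$ satisfies $d_\infty(0)=1$. By Hurwitz's theorem it has no zero in the open unit disc. Let $1/\zeta_1,\dots,1/\zeta_N$ be its zeros on the unit circle, with multiplicity. By Jensen's formula, $N$ is bounded independently of the system.

Choose $\varrho\in(1,2)$ such that $d_\infty$ has no other zero in $|w|\le\varrho$. By Rouch\'e's theorem, for large $k$ the zeros of $d_k$ in this disc are $1/z_{k,1},\dots,1/z_{k,N}$, with $z_{k,i}-\zeta_i$ exponentially small. On $|w|=\varrho$ the matrices $(1-w\Sigma_k)^{-1}$ are bounded. So \eqref{eq:wood} has norm at most $C2^{2ck/5}$ there.

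\emph{Step 2: the rank.} By the residue theorem, $H_k^n$ is the sum of an integral over $|w|=\varrho$ and of the residues of $-w^{-n-1}(1-wH_k)^{-1}$ at the zeros of $d_k$. The integral has norm at most $C2^{2ck/5}\varrho^{-n}$. By \eqref{eq:wood}, the residue at a zero of multiplicity $j$ has rank at most $j\dim V$. So (2) holds with any $R\ge N\dim V$.

Next, $\prod_i(1-wz_{k,i})\,(1-wH_k)^{-1}$ is holomorphic for $|w|\le\varrho$. Its Taylor coefficient of order $n+N$ is $H_k^n\prod_i(H_k-z_{k,i})$. The powers of $H_k$ are uniformly bounded by Lemma~\ref{lem:LY}. So for some $C_3$,
\begin{equation}\label{eq:ann}
\sup_{n\ge C_3k}\Big\|H_k^n\prod_i(H_k-\zeta_i)\Big\|_{(k)}\quad\text{is exponentially small.}
\end{equation}

\emph{Step 3: the $\zeta_i$ are roots of unity.} Fix $\zeta=\zeta_i$, and write $z=z_{k,i}$. Let $H_ku=zu$ with $\|u\|_1=1$. Applying \eqref{eq:reg} to $H_k^k$, and using $|z|^k\to1$, we get $\|u\|_{(k)}\le C$.

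Write $u=\phi|u|$ with $|\phi|=1$, and put $u_j=\phi^j|u|$ for $j\ge1$. The map $\xi\mapsto\xi^j/|\xi|^{j-1}$ is $j$-Lipschitz on $\mathbb C$, so $\|u_j\|_{(k)}\le Cj$.

Let $(\mathsf z_0,\mathsf z_1)$ be one step of the Markov chain defined by $H_k$, with initial density $|u|$. The mean of $\phi(\mathsf z_0)\overline{\phi(\mathsf z_1)}$ is $\int\bar\phi\,H_ku=z$. So the mean of $|\phi(\mathsf z_0)-\zeta\phi(\mathsf z_1)|^2$ is at most $2|z-\zeta|$. Also $H_k|u|\ge|z||u|$, so $\big\|H_k|u|-|u|\big\|_1\le2|z-\zeta|$. Therefore
\[
\|H_ku_j-\zeta^ju_j\|_1\le j\sqrt{2|z-\zeta|}+2|z-\zeta|,
\]
which is exponentially small.

Apply \eqref{eq:ann} to $u_j$ with $n=\lceil C_3k\rceil$, and let $k\to\infty$. We obtain $\prod_i(\zeta^j-\zeta_i)=0$. Thus all powers of $\zeta$ lie in a finite set, and $\zeta$ is a root of unity.

\emph{Step 4.} Choose $q_0$ with $\zeta_i^{q_0}=1$ for all $i$. Put $q=q_0\ell$ and $J=\cL_k^q$. By \eqref{eq:ann}, $(J-1)^N\cL_k^n$ is exponentially small, uniformly in $n\ge C_2k$, for a suitable $C_2$.

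For every integer $t\ge1$,
\[
t(J-1)=J^t-1-\sum_{i<t}\sum_{j<i}J^j(J-1)^2,
\]
and hence $\|(J-1)v\|_{(k)}\le Ct^{-1}\|v\|_{(k)}+Ct\|(J-1)^2v\|_{(k)}$. Optimizing in $t$, we see that if $(J-1)^{i+1}\cL_k^n$ is exponentially small and $i\ge1$, then so is $(J-1)^i\cL_k^n$. This proves (1).
\end{proof}

\section{Physical measures and decay of correlations}\label{sec:phys}

Let $\nu$ be the normalized Lebesgue measure on $\Omega$. Take real functions $f_0,\dots,f_l$ with $\|f_i\|_{lip}\le1$, and a vector of \emph{gaps} $\mathbf n=(n_1,\dots,n_l)$. Put
\[
\mathcal C(\mathbf n)=\int\prod_{i=0}^lf_i\circ F^{n_1+\dots+n_i}\,d\nu,\qquad
\mathcal C_k(\mathbf n)=\int f_l\,\cL_k^{n_l}f_{l-1}\cdots f_1\,\cL_k^{n_1}f_0\,d\nu .
\]
A zero gap only merges two observables, so in the proofs we may assume $n_i\ge1$.

\subsection{Correlations with respect to Lebesgue measure}

\begin{lemma}\label{lem:corr}
For each $l$ there are $C_l,c_l>0$ such that:
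\begin{enumerate}
\item $|\mathcal C(\mathbf n)-\mathcal C_k(\mathbf n)|\le C_l2^{-c_lk}$ whenever $\sum n_i\le k^3$;
\item $|\mathcal C(\mathbf n)-\mathcal C(\mathbf n')|\le C_l2^{-c_lN}$ whenever, for each $i$, either $n_i=n_i'$, or $n_i,n_i'\ge N$ and $n_i\equiv n_i'\pmod q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Approximate each $f_i$ uniformly within $C\delta$ by a combination of hats of mesh $\delta$. Telescope $\mathcal C_{2k}-\mathcal C_k$ into at most $k^3$ terms, each with one factor $\Delta_k$. Proposition~\ref{pr:unif} with one marked time gives
\[
|\mathcal C_{2k}(\mathbf n)-\mathcal C_k(\mathbf n)|\le C_l\big(\delta+k^3\delta^{-(d+2)(l+1)}2^{-c_0k}\big).
\]
Take for $\delta$ a small power of $2^{-k}$, and sum over $k,2k,4k,\dots$. Since $G$ is continuous in $y$, dominated convergence gives $\mathcal C_j(\mathbf n)\to\mathcal C(\mathbf n)$ as $j\to\infty$. This proves (1).

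(2) Let $n_i$ be a largest gap of $\mathbf n$, and assume that it is large. Choose $k\in\KK$ with $C_2k\le n_i-q<2C_2k$. By (1) and Proposition~\ref{pr:per}(1), replacing $n_i$ by $n_i-q$ changes $\mathcal C(\mathbf n)$ by an amount exponentially small in $n_i$.

Repeat this until all gaps are smaller than $N+q$. Each value of the largest gap occurs at most $l$ times, so the total change is exponentially small in $N$. The vectors $\mathbf n$ and $\mathbf n'$ reduce to the same vector.
\end{proof}

\subsection{The components}

Put $H=F^q$. By Lemma~\ref{lem:corr}(2), $H^n_*\nu$ converges weakly to a measure $\mu$. By (H2), the marginal of $\mu$ on $I$ is at most $K\Leb$.

By (H3), the map $x\mapsto G(x,\cdot)$ is continuous in the uniform norm at almost every $x$. So all iterates of $F$ are continuous at $\mu$-almost every point. It follows that
\begin{equation}\label{eq:port}
\int\psi\circ H^n\,d\nu\to\int\psi\,d\mu
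\end{equation}
whenever $\psi(z)$ is a continuous function of finitely many iterates $F^tz$. In particular $\mu$ is $H$-invariant, and $\bar\mu=\frac1q\sum_{i<q}F^i_*\mu$ is $F$-invariant. By \eqref{eq:port}, Lemma~\ref{lem:corr}(2) also holds with $\bar\mu$ in place of $\nu$.

Let $\mathcal I$ be the $\sigma$-algebra of $H$-invariant sets. For Lipschitz $f,g$, the limit
\[
\mathsf B(f,g)=\lim_n\int f\cdot g\circ H^n\,d\bar\mu
\]
exists. By the mean ergodic theorem it equals $\int f\,\EE_{\bar\mu}(g\mid\mathcal I)\,d\bar\mu$. By Lemma~\ref{lem:corr} it is also the limit, as $k\to\infty$ in $\KK$, of
\[
\int g\,\cL_k^{qn}(fu_k)\,d\nu,\qquad\text{where }u_k=\frac1q\sum_{i<q}\cL_k^{qn+i}1\text{ and }n=\lceil C_2k\rceil .
\]
By Proposition~\ref{pr:per}(2), $\mathsf B$ is therefore a pointwise limit of bilinear forms of rank at most $R$. So it has rank at most $R$.

Lipschitz functions are dense in $L^2(\bar\mu)$, so $\mathcal I$ consists of at most $R$ atoms. Hence $\bar\mu=\sum_ap_a\eta_a$, with $p_a>0$ and at most $R$ distinct $H$-ergodic measures $\eta_a$. These are permuted by $F_*$.

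\subsection{Exponential mixing}

The measures $\eta_a$ are linearly independent. So there are Lipschitz functions $\varphi_a$ such that $p_{a'}\int\varphi_a\,d\eta_{a'}$ is $1$ for $a'=a$ and $0$ otherwise. By the ergodic theorem, for bounded $\psi$,
\[
\int\psi\,d\eta_a=\lim_{n\to\infty}\frac1n\sum_{t<n}\int\psi\cdot\varphi_a\circ H^t\,d\bar\mu .
\]
Take $\psi=\prod_if_i\circ F^{t_i}$, and let $N=\min_i(t_i-t_{i-1})$. Apply Lemma~\ref{lem:corr}(2) to $\bar\mu$, with the additional observable $\varphi_a$. It shows that $\int\psi\,d\eta_a$ changes by at most $C_l'2^{-c_l'N}$ when the $t_i$ are replaced by any $t_i'\equiv t_i\pmod q$ with $t_0'=t_0$ and all gaps at least $N$.

Now take Ces\`aro limits in $t_l'$, then in $t_{l-1}'$, and so on. Since $\eta_a$ is $H$-ergodic, the result is $\prod_i\int f_i\circ F^{t_i}d\eta_a$. This proves item (2) of Definition~\ref{def:EM}.

\subsection{The basins}

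Let $\psi=g\circ F^i$, with $g$ Lipschitz and $0\le i<q$. For a finite interval $J$ of nonnegative integers put $\psi_J=\frac1{\#J}\sum_{t\in J}\psi\circ H^t$. By Lemma~\ref{lem:corr}(2),
\[
\int\psi\circ H^t\cdot\psi\circ H^{t'}\,d\nu=\mathrm{const}+O\big(2^{-c'\min(t,t',|t-t'|)}\big).
\]
Hence $\|\psi_J-\psi_{J'}\|^2_{L^2(\nu)}\le C/\min(\#J,\#J')$. So there is a function $\psi^*$ such that $\|\psi_J-\psi^*\|_{L^2(\nu)}^2\le C/\#J$ for all $J$. Then $\psi_{[0,n)}\to\psi^*$ almost everywhere along the squares. Since $\psi$ is bounded, the same holds along all $n$.

Let $\boldsymbol\psi$ be a finite vector of such functions, and put $\Phi(\mathbf v)=\min_a|\mathbf v-\int\boldsymbol\psi\,d\eta_a|$. By \eqref{eq:port},
\[
\int\Phi(\boldsymbol\psi^*)\,d\nu\le\lim_{t\to\infty}\int\Phi(\boldsymbol\psi_{[t,t+n)})\,d\nu+Cn^{-1/2}
=\int\Phi(\boldsymbol\psi_{[0,n)})\,d\mu+Cn^{-1/2}.
\]
Since $\mu\le q\bar\mu$, the right side tends to $0$ as $n\to\infty$ by Birkhoff's theorem.

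Let $g$ run over a countable dense set. There are only finitely many $\eta_a$. So for $\nu$-almost every $z$ there is one index $a$ such that $(g\circ F^i)^*(z)=\int g\circ F^i\,d\eta_a$ for all these $g$ and all $i<q$. Such a point lies in the basin of $\frac1q\sum_{i<q}F^i_*\eta_a$.

This proves item (1) of Definition~\ref{def:EM}. The bound $R$ does not depend on the system, so Theorem~\ref{thm:A} is proved. \qed

\section{Consequences and examples}\label{sec:cor}

\subsection{Proof of Corollary~\ref{cor:univ}}

Every piecewise $C^\infty$ pair belongs to $\mathcal S(1,K)$ for some $K$. Given $K$, choose an integer $e\ge2$ with $(d+1)/(e-1)\le c_*$. Let $\cG_{K,n}$ consist of the piecewise $C^\infty$ pairs in $\mathcal S(1,K)$ such that:
\begin{itemize}
\item the intervals $I_i$ have length at least $1/n$;
\item the inverse branches $\tau_i$ and the pieces of $G$ have $C^e$ norm at most $n$.
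\end{itemize}
Rescale the intervals $I_i$ and $T(I_i)$ affinely to $[0,1]$. A pair is then described by finitely many endpoints and finitely many functions on unit cubes. It depends on these data in a Lipschitz way, if the functions are measured in the $C^1$ norm.

By \cite{KT}, a $C^e$ ball in $d+1$ variables is covered by $\exp O(\delta^{-(d+1)/(e-1)})$ balls of radius $\delta$ for the $C^1$ norm. So case (I) of Theorem~\ref{thm:A} applies to $\cG_{K,n}$. These countably many families contain all piecewise $C^\infty$ pairs.

In the analytic case we require instead that the derivatives of order $j$ be bounded by $n^{j+1}j!$, and that $G$ be $K$-Lipschitz in $y$. By \cite{KT} the covering numbers are then $\exp O(|\log\delta|^{d+2})$, and case (II) applies. \qed

\subsection{Proof of Corollary~\ref{cor:fam}}

The pairs $(T,G_t)$ lie in one class $\mathcal S(s,K)$. Their covering numbers are polynomial in $1/\delta$. So Theorem~\ref{thm:A} applies. \qed

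\subsection{The hypotheses and the conclusion}\label{sec:ex}

In these examples $d=1$ and $T(x)=2x\bmod1$.

\emph{The maps must be more regular than the forcing.} For $G(x,y)=y-\eps\omega(x)$ we get $F_{\eps\omega}=T\times\mathrm{id}$, which has no physical measure. So in Corollary~\ref{cor:univ} we cannot replace $C^\infty$ by $C^r$ with $r<\alpha$, nor analytic by $C^\infty$. The map $G(x,y)=y$ shows that $\eps=0$ must be excluded.

\emph{Several components and periods do occur.} Take $G(x,y)=S(y)$, where $S$ is a smooth map with several attracting cycles in the interior of $Y$. Small neighborhoods of these cycles remain trapping for all small $\eps$.

\emph{The estimate in {\rm(H3)} cannot be replaced by continuity.} Take
\[
G(x,y)=\frac12+\frac1{10}\sum_{j\ge1}j^{-2}\cos(2\pi2^jx),\qquad u=G+\eps\omega,
\]
with $\eps$ small. The physical measure is the image of $\Leb$ under $x\mapsto(Tx,u(x))$. Put $\hat u_j=\int u(x)\cos(2\pi2^jx)\,dx$. The autocorrelation of the coordinate $y$ at time $n$ equals
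\[
\frac1{10}\sum_{j\ge0}(j+n)^{-2}\hat u_j+O(2^{-n}).
\]
The series $\sum_j\hat u_j$ converges absolutely to $\pi^2/120+O(\eps)$. So the decay is of exact order $n^{-2}$, for every $\omega$.

\subsection{Contracting fibers}\label{sec:contr}

Suppose that $G$ is $\lambda$-Lipschitz in $y$ with $\lambda<1$. Proposition~\ref{pr:unif} was used only with one marked time, or with $f_1=\dots=f_{n-1}=1$. In both situations, varying $v_t$ at the first marked time gives $|\Xi|\le C^r2^{-k}\lambda^{(r-1)k}$ for every $\omega$. So Sections~\ref{sec:ms} and~\ref{sec:phys} prove (EM) also for $\omega=0$.

Suppose in addition that $T$ has a unique absolutely continuous invariant probability, and that it is weakly mixing. Then it is the marginal of every $\eta_a$. Any two of the $\eta_a$ thus have $H$-generic points on a common fiber, and so they coincide. This gives $R=1$, which is \cite[Theorem A]{AGP}.

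\section{Norms used in the paper}\label{sec:not}

\begin{description}
\item[$\|\cdot\|_1$] the $L^1$ norm for Lebesgue measure, and the corresponding operator norm.
\item[$\|\cdot\|_{lip}$] the Lipschitz norm, used for observables.
\item[$|\cdot|_s$] the oscillation seminorm along the base, a variant of the one in \cite{Ke}.
\item[$\|\cdot\|_{\infty,1}$] the essential supremum over the base of the $L^1$ norm on the fiber.
\item[{$[\,\cdot\,]$}] the sum of $|\cdot|_s$ and the $L^1$ H\"older seminorm along the fiber.
\item[$\|\cdot\|_{(k)}$] the norm $\|\cdot\|_{\infty,1}+2^{-k}[\,\cdot\,]$, adapted to a noise of size $2^{-k}$.
\end{description}

\end{document}
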